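\documentclass{amsproc}

\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\THH}{\operatorname{THH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{The algebraic $K$-theory spectra\\ of division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

The algebraic $K$-theory of a commutative field is far from arbitrary.
Suslin~\cite{suslin} identified the $\ell$-adic $K$-theory of an
algebraically closed field of characteristic different from $\ell$
with connective topological $K$-theory, and Geisser and
Levine~\cite{gl} expressed the $p$-adic $K$-theory of a field of
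characteristic $p$ by logarithmic forms. For general associative
rings, the comparison theorems are relative. With finite coefficients,
the fiber of the cyclotomic trace is insensitive to nilpotent ideals,
by McCarthy~\cite{mccarthy}, and satisfies excision, by Geisser and
Hesselholt~\cite{gh}; see also Land and Tamme~\cite{lt}. These theorems
move the problem from a given ring to simpler ones, and they stop at
division rings. In this paper, we determine which spectra occur as the
$K$-theory of a division ring, and we show that each of them also
occurs as the fiber of the cyclotomic trace.

If $D$ is a division algebra over a field $k$, of any dimension, then
$K(D)$ is a connective module over the ring spectrum $K(k)$, and
$K_0(D)$ is infinite cyclic. There is no further restriction:

\begin{introthm}\label{main}Let $k$ be a perfect field, and let $M$ be
a connective $K(k)$-module with $\pi_0M \cong \mathbb{Z}$. Then there
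exist a division algebra $D$ with center $k$ and an equivalence of
$K(k)$-modules
$$K(D) \simeq M.$$
Moreover, $D$ can be chosen such that $\THH(D)$ is zero.
\end{introthm}

The last statement implies that the topological cyclic homology of $D$
vanishes at all primes. By contrast, the $p$-adic cyclotomic trace is
an isomorphism in large degrees for curves over a perfect field of
characteristic $p$~\cite{gh} and, more generally, for commutative
$\mathbb{F}_p$-algebras of finite Krull dimension whose residue fields
have bounded $p$-rank~\cite{cmm}. Since prime fields are perfect, we
obtain the following classification:

\begin{introthm}\label{spectra}A spectrum is equivalent to the
$K$-theory of a division ring if and only if it is connective, has
$\pi_0 \cong \mathbb{Z}$, and admits a module structure over
$K(\mathbb{Q})$ or over $K(\mathbb{F}_p)$, for some prime $p$.
\end{introthm}

In particular, the higher $K$-theory of any algebra over a field,
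however singular, is that of a division ring:

\begin{introthm}\label{algebras}For every unital associative algebra
$A$ over a perfect field $k$, there exist a division $k$-algebra $D$
and an equivalence of infinite loop spaces $BGL(D)^+ \simeq BGL(A)^+$.
\end{introthm}

We deduce these results from a relative statement. We say that a
division $k$-algebra $D$ is \emph{absolute} if $\Delta \otimes_k D$ is
a division ring, for every finite dimensional division $k$-algebra
$\Delta$. This is no condition if $k$ is algebraically closed.

\begin{introthm}\label{relative}Let $D$ be an absolute division algebra
over a perfect field $k$, and let $\varphi \colon K(D) \to M$ be a map
of $K(k)$-modules that is surjective on all homotopy groups and
bijective on $\pi_0$. Then $\varphi$ extends to an equivalence
$K(D') \to M$, for some absolute division algebra $D' \supset D$ with
center $k$ and with $\THH(D') = 0$.
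\end{introthm}

For example, every Postnikov section of $K(\mathbb{C})$ is the
$K$-theory of a complex division algebra. Hence, the Bott element can
act nilpotently, of any prescribed order, on the mod $\ell$ $K$-groups
of such an algebra.

Realization theorems go back to Claborn~\cite{claborn}, who showed that
every abelian group is a class group. The closest earlier result is the
theorem of Ramzi, Sosnilo, and Winges~\cite{rsw} that every spectrum is
the $K$-theory of a stable $\infty$-category. Their proof forms cones
of exact functors, an operation that is not available for division
rings. We point out what is not achieved here. Our division rings are
built by transfinite induction, and we prove nothing about those that
are finitely generated or finite dimensional over the center. Nor do we
decide whether the rigidity theorem of~\cite{cmm} extends to adically
complete noncommutative rings.

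To prove Thm.~\ref{relative}, we must kill a given class
$x \in K_q(D)$ in a larger division ring without killing anything that
$\varphi$ detects. We represent $x$ by a homomorphism
$\rho \colon \Gamma \to GL_m(D)$ from an ordered group. We may then
adjoin a copy $\lambda$ of $\Gamma$ that centralizes $D$, and a matrix
$v$ such that
$$v^{-1}\lambda(\gamma)v = \rho(\gamma)\lambda(\gamma).$$
This relation is a form of Fell's absorption principle, and it kills
$x$. But if $m > 1$, then it kills much more. For instance, it turns
every eigenvalue in $k$ of every $\rho(\gamma)$ into a commutator. We
show in Sect.~\ref{free} that, for $m = 1$, there is no such loss,
provided that $\rho$ satisfies a condition on eigenvalues. The main
step, carried out in Sect.~\ref{rankone}, is then to enlarge $D$,
without loss, so that $x$ is represented in rank one. To this end, we
construct a division ring inside
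$$M_n(E)((t)) \times M_{n+1}(E)((t)),$$
for a suitable $E \supset D$, whose congruence subgroups do not
contribute to homology. Its units reduce modulo $t$ to matrices of
large size, and the difference of the two reductions gives a retraction
onto $K(D)$. Sects.~\ref{groups} and~\ref{series} supply the ordered
groups and the $K$-theory of their division rings of series, and the
proofs are completed in Sect.~\ref{proofs}.

Throughout, $k$ is a perfect field, division rings are $k$-algebras,
groups act on them by $k$-algebra automorphisms, and vector spaces are
right vector spaces. A bar indicates base change to an algebraic
closure $\bar{k}$. An \emph{ordered} group carries a total order that
is invariant under left and right multiplication, and a map of spaces
is \emph{acyclic} if its homotopy fibers have the integral homology of
a point. We work in the $\infty$-category of $K(k)$-modules. Groups act
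trivially on $M$, so an equivariant map $K(\kappa) \to M$ is a map from
the homotopy orbits. A semi-linear representation $V$ of a group $H$ on
a finite dimensional $\kappa$-vector space has a class
$[V] \in \pi_0K(\kappa)^{hH}$, which is additive in short-exact
sequences. In transfinite constructions, we take unions at limit
ordinals. Since $K$-theory commutes with filtered colimits, the maps
constructed up to that point extend to the union.

\section{Ordered groups}\label{groups}

The aim of this section is the following refinement of the theorem of
Kan and Thurston~\cite{kt}. The homological argument is modeled on the
proof that mitotic and binate groups are acyclic~\cite{bdh,berrick}.

\begin{thm}\label{kanthurston}For every pointed connected space $X$,
there exist an ordered group $\Lambda$ and an acyclic map
$B\Lambda \to X$.
\end{thm}

Let $\mathcal{N}$ be the class of finitely generated residually
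torsion-free nilpotent groups. By Malcev~\cite{malcev}, it is closed
under finite free products. We say that a group is \emph{locally in}
$\mathcal{N}$ if its finitely generated subgroups are in $\mathcal{N}$.
Such a group can be ordered. Indeed, torsion-free nilpotent groups can
be ordered, and the existence of an order is a local property that
passes to products and subgroups.

\begin{lem}\label{hnn}Let $H$ be locally in $\mathcal{N}$, let
$\Gamma \in \mathcal{N}$, and let $f \colon \Gamma \to H$ be a
homomorphism. Let $\Gamma$ act on $G = H * \langle v \rangle$ by fixing
$H$ and by $\gamma(v) = vf(\gamma)$. Then $G \rtimes \Gamma$ is locally
in $\mathcal{N}$.
\end{lem}

\begin{proof}We may assume that $H$, and hence $G$, is in
$\mathcal{N}$. Let $\mathfrak{g}_c$ be the rational Lie algebra of the
largest torsion-free nilpotent quotient of $G$ of class at most $c$.
The group $\Gamma$ acts trivially on the subspace $H_1(H,\mathbb{Q})$
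of $H_1(G,\mathbb{Q})$ and on the quotient. The lower central quotients
of $\mathfrak{g}_c$ are quotients of tensor powers of
$H_1(G,\mathbb{Q})$, so $\Gamma$ acts through a unipotent algebraic
subgroup $P_c$ of $\operatorname{Aut}(\mathfrak{g}_c)$. The groups
$\exp(\mathfrak{g}_c) \rtimes P_c(\mathbb{Q})$ are torsion-free
nilpotent, and the maps from $G \rtimes \Gamma$ to these groups and to
$\Gamma$ separate points.
\end{proof}

Consider a sequence $F_0 \to F_1 \to \cdots$ of pointed connected
spaces with pointed self-maps $e$ that commute with the structure maps.
We say that it is \emph{absorbing} if for every $i$, every
$\Gamma \in \mathcal{N}$, and every pointed map
$s \colon B\Gamma \to F_i$, the structure map extends to a map
$$\mu \colon F_i \times B\Gamma \to F_{i+1}$$
such that $\mu \circ (s,\id)$ and $\mu \circ (es,\id)$ are freely
homotopic.

\begin{lem}\label{tower}For every pointed connected space $X$, there is
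a sequence of aspherical spaces $Z_0 \subset Z_1 \subset \cdots$ over
$X$ with the following properties. The fundamental groups are locally
in $\mathcal{N}$, the inclusions are injective on fundamental groups,
and the homotopy fibers of the maps $Z_i \to X$, with the constant
self-maps, form an absorbing sequence.
\end{lem}

\begin{proof}Let $Z_0$ be a wedge of circles whose fundamental group
surjects onto that of $X$. Suppose that $p \colon Z \to X$ has been
constructed, with homotopy fiber $F$. A pointed map
$s \colon B\Gamma \to F$ consists of a map $f \colon B\Gamma \to Z$ and
a null-homotopy $h$ of $pf$. We define
$$Z' = (Z \times B\Gamma) \cup (B\Gamma \times [0,1]),$$
where $(b,0)$ is identified with $(f(b),b)$ and $(b,1)$ with $(*,b)$.
The attaching maps are injective on fundamental groups. Hence, $Z'$ is
aspherical, and its fundamental group is obtained from
$\pi_1Z \times \Gamma$ by adjoining an element $v$ with
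$v^{-1}(1,\gamma)v = (f(\gamma),\gamma)$. This is the group of
Lemma~\ref{hnn}. We map $Z'$ to $X$ by $p \circ \operatorname{pr}_1$ on
the product and by $h$ on the cylinder. The inclusion of the product
induces a map $\mu$ from $F \times B\Gamma$ to the new homotopy fiber,
and the cylinder lifts to a homotopy from $\mu \circ (s,\id)$ to
$\mu \circ (*,\id)$. We obtain $Z_{i+1}$ from $Z_i$ by applying this
construction transfinitely, once for every pointed map from some
$B\Gamma$ to the homotopy fiber of $Z_i \to X$.
\end{proof}

\begin{prop}\label{absorbing}For every absorbing sequence and every
field $\mathbb{F}$, the self-maps $e$ induce the identity on
$\operatorname{colim}_i H_*(F_i,\mathbb{F})$.
\end{prop}

\begin{proof}We argue by induction on the degree $q$, for all absorbing
sequences at once. The case $q = 0$ is clear. Assume the statement in
degrees less than $q$. For any pointed connected space $X$, the
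homotopy fiber of the map $\bigcup Z_i \to X$ of Lemma~\ref{tower} then
has no reduced homology in these degrees. By the Serre spectral
sequence, this map is surjective on $H_q$. Hence, every class in
$H_q(X,\mathbb{F})$ is in the image of a pointed map $B\Gamma \to X$
with $\Gamma \in \mathcal{N}$.

We apply this to $X = F_i$ and write a given class as $s_*z$. The image
of $z$ under the diagonal has the form
$z \otimes 1 + \sum z_j' \otimes z_j''$, where the $z_j'$ have degree
less than $q$. After increasing $i$, we may assume that
$s_*z_j' = e_*s_*z_j'$, for all $j$. We now choose $\mu$ and evaluate
the two homotopic maps on $z$. The terms in the sum cancel, and we
conclude that $s_*z$ and $e_*s_*z$ have the same image in
$H_q(F_{i+1},\mathbb{F})$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{kanthurston}]We let $\Lambda$ be the
fundamental group of $\bigcup Z_i$. By Prop.~\ref{absorbing}, the
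homotopy fiber of $B\Lambda \to X$ has trivial reduced homology with
coefficients in every field, and therefore, with integral coefficients.
\end{proof}

\section{Malcev-Neumann series}\label{series}

Let an ordered group $\Lambda$ act on a division ring $\kappa$. The
formal sums $\sum c_aa$ with $c_a \in \kappa$ and with well-ordered
support in $\Lambda$ form a division ring $\kappa((\Lambda))$, in which
$aca^{-1} = a(c)$~\cite[Sect.~2.4]{cohn}. It is absolute if $\kappa$
is. We prove the following result.

\begin{thm}\label{retraction}The assembly map
$K(\kappa)_{h\Lambda} \to K(\kappa((\Lambda)))$ admits a $K(k)$-linear
retraction.
\end{thm}

We write $D = \kappa((\Lambda))$ and let
$w \colon D \to \Lambda \cup \{\infty\}$ be the valuation given by the
least element of the support. A basis $e = (e_1,\dots,e_n)$ of a
$D$-vector space $W$ \emph{splits} a function
$\alpha \colon W \to \Lambda \cup \{\infty\}$ if the $\alpha(e_i)$ are
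in $\Lambda$ and
$$\alpha(e_1x_1 + \dots + e_nx_n) = \min_i \alpha(e_i)w(x_i).$$
A \emph{norm} is a function that is split by some basis. Let $Y$ be the
simplicial set whose $j$-simplices are the tuples
$(\alpha_0,\dots,\alpha_j)$ of norms on $W$ that are split by a common
basis. It replaces the space of norms of Goldman and Iwahori~\cite{gi},
whose convex structure is not available for a non-abelian $\Lambda$.

\begin{prop}\label{contractible}The simplicial set $Y$ is contractible.
\end{prop}

\begin{proof}We fix a complete flag $W_1 \subset \dots \subset W_n = W$
and let $\mathcal{B}_r$ be the set of bases $e$ such that
$e_1,\dots,e_s$ span $W_s$, for all $s \leqslant r$. Let $Y(e)$ consist
of all tuples of norms split by $e$, and let $Y_r$ be the union of the
$Y(e)$ with $e \in \mathcal{B}_r$. Then $Y_0 = Y$, and every non-empty
intersection of the $Y(e)$ is contractible. We note that if $e$ splits
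$\alpha$, and if $g$ is an automorphism of $W$ with
$\alpha(g^{\pm 1}e_i) \geqslant \alpha(e_i)$, for all $i$, then $g$
preserves $\alpha$, and hence, $ge$ splits $\alpha$.

Up to scaling, the bases in $\mathcal{B}_n$ are obtained from one of
them, $e$, by unipotent triangular matrices. Any finite number of them
therefore split a common norm: it suffices to choose
$\alpha(e_n),\dots,\alpha(e_1)$ successively large enough. It follows
that $Y_n$ is contractible.

It remains to show that $Y_{r+1} \to Y_r$ is a weak equivalence. By the
gluing lemma, it is enough to show that $Q \cap Y_{r+1}$ is
contractible, for every non-empty finite intersection $Q$ of the $Y(e)$
with $e \in \mathcal{B}_r$. Let $e$ be one of the bases that define
$Q$. After scaling it, we have
$$z = \sum_{i \in I} e_i \in W_{r+1} \smallsetminus W_r,$$
for some $I \subset \{r+1,\dots,n\}$. For $i \in I$, let
$Q_i \subset Q$ consist of the tuples of norms with
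$\alpha(e_i) = \alpha(z)$. We claim that $Q \cap Y_{r+1}$ is the union
of the $Q_i$. The remark above shows that the norms in $Q_i$ are split
by the basis in which $z$ replaces $e_i$, so $Q_i \subset Y_{r+1}$.
Conversely, suppose that a simplex of $Q$ is split by
$e' \in \mathcal{B}_{r+1}$. We may assume that $e_{r+1}' - z \in W_r$.
Let $\xi$ be the coordinate function of $e_{r+1}'$. Since $\xi(z) = 1$,
there exists $i \in I$ with $w(\xi(e_i)) \leqslant 1$. Then every norm
$\alpha$ of the simplex satisfies
$$\alpha(e_i) \leqslant \alpha(e_{r+1}')w(\xi(e_i))
\leqslant \alpha(e_{r+1}') \leqslant \alpha(z) \leqslant \alpha(e_i),$$
which proves the claim.

The set of vertices of $Q$ is closed under left multiplication by
$\Lambda$ and under pointwise minimum. In every non-empty $Q_i$, we can
therefore choose a norm $\alpha_i$ with $\alpha_i(z) = 1$, and the
minimum of these norms is a vertex of every non-empty $Q_i$. Hence, the
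union of the $Q_i$ is contractible.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{retraction}]Let $\mathcal{Y}[j]$ be
the $k$-linear additive category of finite dimensional $D$-vector
spaces with $j+1$ norms that are split by a common basis. The morphisms
are the linear maps $g$ with $\alpha_i'(gu) \geqslant \alpha_i(u)$, for
all $i$ and $u$. These categories form a simplicial category. The
realization of the groupoids of isomorphisms is the disjoint union over
$n$ of the spaces $Y_{hGL_n(D)}$, and group completion commutes with
realization. So by Prop.~\ref{contractible}, the forgetful functor
induces an equivalence
$$|K(\mathcal{Y}[-])| \xrightarrow{\sim} K(D).$$

Every object of $\mathcal{Y}[j]$ is a sum of lines $D_a$, where
$a \in \Lambda^{j+1}$ lists the norms of $1 \in D$. A morphism
$D_a \to D_b$ is an element $x \in D$ with $b_iw(x) \geqslant a_i$, for
all $i$. Let $\mathcal{Z}[j]$ be the additive category generated by the
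$D_a$ and by the morphisms $x = cg$ with $c \in \kappa$,
$g \in \Lambda$, and $bg = a$. It is a sum of copies of the category of
$\kappa$-vector spaces, one for each orbit of the free action of
$\Lambda$ on $\Lambda^{j+1}$, and
$$K(\mathcal{Z}[j]) \simeq
(\Lambda^{j+1}_+ \wedge K(\kappa))_{h\Lambda}.$$
Hence, $|K(\mathcal{Z}[-])| \to K(D)$ is the assembly map.

Let $\mathcal{Y}'[j]$ be the quotient of $\mathcal{Y}[j]$ by the ideal
of morphisms with $\alpha_i'(gu) > \alpha_i(u)$, for all $i$ and all
$u \neq 0$. The simplicial operators preserve these ideals. In
$\mathcal{Y}'[j]$, the endomorphism ring of a line is $\kappa$, and an
endomorphism that factors through a non-isomorphic line is zero. So the
endomorphism ring of a sum of $n$ pairwise non-isomorphic lines is the
sum of the diagonal $\kappa^n$ and a nilpotent ideal. Homotopy
$K$-theory is Morita invariant, commutes with filtered colimits, is
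insensitive to nilpotent ideals, and agrees with $K$-theory on division
rings~\cite{weibel}. It follows that the composite
$$K(\mathcal{Z}[j]) \to K(\mathcal{Y}[j]) \to KH(\mathcal{Y}'[j])$$
is an equivalence of $K(k)$-modules. The retraction is obtained by
realization.
\end{proof}

We also record the usual specialization map, in the form that we need.

\begin{lem}\label{specialization}Let $V$ be a $k$-algebra that is a
possibly noncommutative discrete valuation ring, with residue division
ring $\kappa$ and with a uniformizer $t$ such that
$ta - at \in t^2V$, for all $a \in V$. Then the reduction
$K(V) \to K(\kappa)$ extends to a $K(k)$-linear map
$K(V[t^{-1}]) \to K(\kappa)$, naturally in $(V,t)$.
\end{lem}

\begin{proof}By localization and d\'{e}vissage~\cite{quillen},
$K(V[t^{-1}])$ is the cofiber of the transfer $K(\kappa) \to K(V)$. The
composite of the transfer and the reduction is induced by the bimodule
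$\kappa \otimes_V^L \kappa$, whose homology is $\kappa$ in degree zero
and $tV/t^2V$ in degree one. The element $t$ identifies these two
bimodules, so additivity gives a natural null-homotopy.
\end{proof}

\section{Free fields}\label{free}

In this section, we extend equivariant maps out of $K$-theory across
the adjunction of free variables. We first recall some results of
Cohn~\cite[Chaps.~4--5]{cohn}. A square matrix over a ring is
\emph{full} if it does not factor through a free module of smaller
rank. If $R$ is a semifir, then the universal localization of $R$ at
the full matrices is a division ring, the \emph{universal field} of
$R$. Automorphisms of $R$ extend to it, and the rank of a matrix over
the universal field is at least its rank over any other division ring
to which $R$ maps. Free algebras over a division ring are firs, and so
are coproducts of firs over a common division subring. Firs are
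hereditary. If $C$ is a central subfield of a division ring $\kappa$,
we write
$$\kappa_C\langle Z \rangle = \kappa *_C C\langle Z \rangle
\subset U_C(\kappa,Z)$$
for the free ring on a set $Z$ and its universal field.

Now let $\kappa$ be absolute, let $U = U_k(\kappa,Z)$, and let
$B \subset U$ be the $\kappa$-vector space with basis $\{1\} \cup Z$.
Suppose that a group $\Lambda$ acts on $\kappa$ and that this action
extends to a semi-linear action on $B$. Then $\Lambda$ acts on $U$. For
a subgroup $H \subset \Lambda$, we call a composition factor of a
finite dimensional $H$-stable subspace of $B$ an \emph{$H$-factor}. If
$H$ is generated by $h$, if $L$ is an $H$-factor, and if
$\alpha \in \bar{k}^{\times}$, then $\bar{L}(\alpha)$ denotes $\bar{L}$
with the operator $\alpha h$. We say that $B$ is \emph{admissible} if

(i) for every $H$, all $H$-factors are one-dimensional; and

(ii) for every $h \in \Lambda$ and all $\langle h \rangle$-factors $L$
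and $L'$, an isomorphism $\bar{L}(\alpha) \cong \bar{L}'(\beta)$ exists
only if $\alpha = \beta$.

\noindent Finally, we say that $\Lambda$ acts on a division ring $E$
\emph{without eigenvalues} if $h(u) = \alpha u$ with $h \in \Lambda$,
$0 \neq u \in \bar{E}$, and $\alpha \in \bar{k}$ implies $\alpha = 1$.

\begin{thm}\label{extension}Suppose that $B$ is admissible. Then
$\Lambda$ acts on $U$ without eigenvalues. Moreover, let
$\varphi \colon K(\kappa) \to M$ be an equivariant map of
$K(k)$-modules such that $\varphi[L] = \varphi[\kappa]$ in $M^0(BH)$,
for every subgroup $H$ and every $H$-factor $L$. Then $\varphi$ extends
to an equivariant map of $K(k)$-modules $K(U) \to M$.
\end{thm}

\begin{lem}\label{absolute}If $\kappa$ is absolute, then so is
$U_C(\kappa,Z)$, for every central subfield $C \supset k$.
\end{lem}

\begin{proof}Let $R = \kappa_C\langle Z \rangle$ and
$F = U_C(\kappa,Z)$, and let $\Delta$ be a finite dimensional division
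algebra. The ring $\Delta \otimes R$ is the coproduct of
$\Delta \otimes \kappa$ and $(\Delta \otimes C)\langle Z \rangle$ over
the division ring $\Delta \otimes C$, so it is a fir. Let $F'$ be its
universal field. A full matrix over $R$ is invertible over the artinian
ring $\Delta \otimes F$, and hence, is full over $\Delta \otimes R$.
This gives a homomorphism $\Delta \otimes F \to F'$. If $\Delta$ is a
Galois extension of $k$, then the homomorphism is Galois equivariant,
so its kernel descends to a proper ideal of $F$ and is zero. Hence,
$k' \otimes F$ is a division ring, for every finite extension $k'$ of
$k$. Taking $k'$ to be the center of $\Delta$, we find that
$\Delta \otimes F$ is simple. So it embeds in $F'$ and is a division
ring.
\end{proof}

Following Schofield~\cite{schofield}, we linearize by means of the
hereditary ring
$$T = \begin{pmatrix} k & B \cr 0 & \kappa \end{pmatrix}
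\subset M_2(U).$$
Let $P_1 = (k,B)$ and $P_2 = (0,\kappa)$ be its rows. To a finite
dimensional $k$-vector space $W$ and a finite dimensional
$\kappa$-subspace $J \subset W \otimes_k B$, we associate the
$T$-module $(W,J)$ with resolution
\begin{equation}\label{resolution}
0 \to J \otimes_{\kappa} P_2 \to W \otimes_k P_1 \to (W,J) \to 0.
\end{equation}
A homomorphism $(W,J) \to (W',J')$ is a $k$-linear map $W \to W'$ that
carries $J$ into $J'$. Let $\mathcal{T}$ be the category of the modules
$(W,J)$ for which $J \otimes_{\kappa} U \to W \otimes_k U$ is
bijective. We define $\bar{\mathcal{T}}$ in the same way from
$\bar{k}$, $\bar{\kappa}$, $\bar{B}$, and $\bar{U}$.

\begin{lem}\label{torsion}The categories $\mathcal{T}$ and
$\bar{\mathcal{T}}$ are closed under kernels and cokernels, and their
objects have finite length. There is an equivariant cofiber sequence of
$K(k)$-modules
$$K(\mathcal{T}) \to K(T) \to K(U),$$
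and the $T$-module $(U,U)/P_2$ is the directed union of its submodules
that belong to $\mathcal{T}$.
\end{lem}

\begin{proof}Given a homomorphism $(W,J) \to (W',J')$, let $W_0$ and
$W_1$ be the kernel and image of $W \to W'$, and let
$J_0 = J \cap (W_0 \otimes B)$ and $J_1 = J' \cap (W_1 \otimes B)$.
Since $J_i \otimes U \to W_i \otimes U$ is injective, we have
$$\dim J \leqslant \dim J_0 + \dim J_1 \leqslant
\dim W_0 + \dim W_1 = \dim J.$$
So the kernel and image are $(W_0,J_0)$ and $(W_1,J_1)$, and both are
in $\mathcal{T}$. The first statement follows.

The universal localization of $T$ at the map $P_2 \to P_1$ given by
$1 \in B$ is $M_2(\kappa_k\langle Z \rangle)$, and $M_2(U)$ is a
universal localization of the latter ring. A universal localization of
a hereditary ring is stably flat~\cite[Chap.~4]{schofield}. By Neeman
and Ranicki~\cite{nr}, the derived category of $M_2(U)$ is therefore
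the quotient of that of $T$ by the subcategory generated by the perfect
complexes that become acyclic, and there is a corresponding
localization sequence in $K$-theory. A perfect complex over $T$ is the
sum of its shifted homology modules, and a finitely presented module is
the sum of a module $(W,J)$ and copies of $P_2$. Hence, the perfect
complexes that become acyclic are those with homology in $\mathcal{T}$.
They carry a bounded $t$-structure with heart $\mathcal{T}$, so their
$K$-theory is $K(\mathcal{T})$~\cite{barwick}.

Finally, $(U,U)/P_2$ is the cone of the localization map of $P_2$. It
is therefore a filtered colimit of such complexes, and, on passing to
homology, of objects of $\mathcal{T}$. The images of these objects in
the colimit are in $\mathcal{T}$ by the first statement.
\end{proof}

From now on, we assume that $B$ is admissible.

\begin{lem}\label{eigenspaces}Let $(W,J) \in \bar{\mathcal{T}}$, and
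let $h \in \Lambda$ and $\pi \in GL(W)$ satisfy $(\pi \otimes h)J = J$.
Let $W_{\alpha}$ be the generalized eigenspaces of $\pi$. Then $(W,J)$
is a direct sum of modules $(W_{\alpha},J_{\alpha})$, and the
composition factors of $J_{\alpha}$ under $\pi \otimes h$ have the form
$\bar{L}(\alpha)$, with $L$ an $\langle h \rangle$-factor.
\end{lem}

\begin{proof}The smallest subspace $B' \subset B$ with
$J \subset W \otimes \bar{B}'$ is finite dimensional and $h$-stable.
The composition factors of $W_{\alpha} \otimes \bar{B}'$ have the form
$\bar{L}(\alpha)$, and by~(ii), no factor occurs for two values of
$\alpha$. So every stable subspace of $W \otimes \bar{B}'$ is the sum
of its intersections with the $W_{\alpha} \otimes \bar{B}'$.
\end{proof}

Let $S = (W,J)$ be a simple object of $\mathcal{T}$. Then
$\Delta = \End(S) \subset \End_k(W)$ is a finite dimensional division
algebra. Let $H \subset \Lambda$ be the stabilizer of the isomorphism
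class of $S$. The group
$$\tilde{H} = \{(\pi,h) \in GL(W) \times H \mid
(\pi \otimes h)J = J\}$$
is an extension of $H$ by $\Delta^{\times}$.

\begin{lem}\label{isotypic}The composition factors of the
representation $W$ of $\tilde{H}$ are all isomorphic and have dimension
one over $\Delta$.
\end{lem}

\begin{proof}Let $(\pi,h) \in \tilde{H}$. Since $k$ is perfect, the
semi-simple part $\pi_s$ is defined over $k$, and by
Lemma~\ref{eigenspaces}, it lies in $\Delta$. In particular, every
$h \in H$ has a lifting with $\pi$ unipotent. Let $k'$ be the center of
$\Delta$, and let $Q$ be the finite group of automorphisms of $k'$
induced by conjugation by $\tilde{H}$. Its elements are unipotent as
$k$-linear maps. So $Q$ is trivial in characteristic zero and is a
$p$-group in characteristic $p$.

Let $\tilde{H}_0$ be the centralizer of $\Delta$ in $\tilde{H}$. For
$(\pi,h) \in \tilde{H}_0$, we have $\pi_s \in k'$, so $\pi$ is a
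$k'$-linear map with a single eigenvalue. We claim that
$(\pi,h) \mapsto \pi_s$ is a homomorphism on $\tilde{H}_0$. It suffices
to show that an irreducible subquotient $V$ of
$W \otimes_{k'} \bar{k}$ is one-dimensional. The image of $\tilde{H}_0$
in $PGL(V)$ acts on $\End(V)$ by unipotent operators, so it is
nilpotent by Kolchin's theorem. If $\pi$ represents a central element
of this image, then its conjugates on $V$ are scalar multiples of
$\pi$. The scalars are equal to $1$, since $\pi$ has a single
eigenvalue, so $\pi$ is a scalar by Schur's lemma. Hence, the image is
trivial, and the claim follows.

The kernel $N$ of this homomorphism is normal in $\tilde{H}$ and acts
on $W$ by unipotent operators. So it acts trivially on every
composition factor. By the Skolem-Noether theorem, $\tilde{H}/N$ is an
extension of $Q$ by $\Delta^{\times}$, and the composition factors are
simple modules over the corresponding crossed product $\Delta * Q$.
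This algebra is simple, since $Q$ acts faithfully on $k'$, so they are
all isomorphic. Write $\Delta * Q = M_j(\Delta_0)$, and let $e$ be the
dimension over $\Delta$ of the simple module. Then $ej = |Q|$ and
$j\deg\Delta_0 = |Q|\deg\Delta$. Hence, $e$ divides both $|Q|$ and
$\deg\Delta_0$. But the degree of a division algebra over a perfect
field of characteristic $p$ is prime to $p$, so $e = 1$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{extension}]Suppose that
$h(u) = \alpha u$ with $0 \neq u \in \bar{U}$. By Lemma~\ref{torsion},
there is a smallest submodule $(W,J) \in \bar{\mathcal{T}}$ of
$(\bar{U},\bar{U})/\bar{P}_2$ with $u \in W \subset \bar{U}$. It is
stable under $h$, and $J$ is the kernel of the multiplication
$W \otimes \bar{B} \to \bar{U}/\bar{\kappa}$. We decompose it as in
Lemma~\ref{eigenspaces}, with $\pi$ the restriction of $h$. The
multiplication $J \to \bar{\kappa}$ is equivariant, so by~(ii), it
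vanishes on $J_{\beta}$, for $\beta \neq 1$. But $J_{\beta}$ spans
$W_{\beta} \otimes \bar{U}$, so the multiplication
$W_{\beta} \otimes \bar{U} \to \bar{U}$ is zero, and $W_{\beta} = 0$.
Since $u \in W_{\alpha}$, we find that $\alpha = 1$.

The diagonal subring of $T$ gives an equivariant equivalence
$K(k) \oplus K(\kappa) \simeq K(T)$. We map the second summand to $M$
by $\varphi$, and the first by the restriction of $\varphi$ to $K(k)$.
By Lemma~\ref{torsion}, it suffices to show that the composite
$K(\mathcal{T}) \to M$ is equivariantly null. By d\'{e}vissage,
$K(\mathcal{T})$ is the sum of the spectra $K(\mathcal{T}_S)$, where
$\mathcal{T}_S$ is the category of sums of copies of a simple object
$S$. The group $\Lambda$ permutes the summands, so it is enough to find
an $H$-equivariant null-homotopy on $K(\mathcal{T}_S)$, where
$S = (W,J)$ and $H$ are as above.

Every finite dimensional $\tilde{H}$-stable subquotient $V$ of
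$W \otimes B$ defines an $H$-equivariant $k$-linear functor
$\operatorname{Hom}(S,-) \otimes_{\Delta} V$ from $\mathcal{T}_S$ to
$\kappa$-vector spaces. Composition with $\varphi$ gives an equivariant
map $\varphi_V \colon K(\mathcal{T}_S) \to M$, whose homotopy class is
additive in $V$. By~(\ref{resolution}), the map in question is
$$\varphi_{W \otimes \kappa} - \varphi_J.$$
Let $W_1$ be the composition factor of $W$ from Lemma~\ref{isotypic}.
If $L$ is an $H$-factor, then $W_1 \otimes L$ has dimension one over
the division ring $\Delta^{\operatorname{op}} \otimes \kappa$, so it is
simple. Since $J \subset W \otimes B'$, for a finite dimensional
$H$-stable subspace $B'$, all composition factors of $J$ and of
$W \otimes \kappa$ have this form. Both have $\dim_{\Delta}W$ of them.
Finally, $\varphi_{W_1 \otimes L}$ is the composite of the equivariant
map $K(\mathcal{T}_S) \to K(k)$ defined by $W_1$ and the equivariant
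$K(k)$-linear map $K(k) \to M$ classified by $\varphi[L]$. By
assumption, it does not depend on $L$. So the difference is null.
\end{proof}

\section{Reduction to rank one}\label{rankone}

We now show that every class can be represented by units. A
homomorphism $f \colon \Gamma \to D^{\times}$ is a representation of
rank one, and we regard $[f]-1$ as a map
$\Sigma^{\infty}B\Gamma \to K(D)$.

\begin{thm}\label{units}Let $D$ be absolute, and let $x \in K_q(D)$
with $q \geqslant 1$. Then there exist an absolute division ring
$D' \supset D$, a $K(k)$-linear retraction
$\sigma \colon K(D') \to K(D)$, an ordered group $\Gamma$, and a
homomorphism $f \colon \Gamma \to D'^{\times}$ with the following
properties:

(i) The image of $x$ in $K_q(D')$ is in the image of $([f]-1)_*$.

(ii) The map $\sigma \circ ([f]-1)$ factors through
$x \colon S^q \to K(D)$.

(iii) If $f(\gamma)$ is conjugate in $\bar{D}'$ to $\alpha f(\gamma')$,
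where $\gamma,\gamma' \in \Gamma$ and $\alpha \in \bar{k}$, then
$\alpha = 1$.
\end{thm}

We choose $m \geqslant 3$ such that $x$ comes from $\pi_qBGL_m(D)^+$,
fix $n > 2m$, and write
$$A(E) = M_n(E) \times M_{n+1}(E), \hskip6mm C = k((t)).$$
By a \emph{system}, we mean the following data:

(a) an orderable group $\Lambda$ that acts without eigenvalues on an
absolute division ring $E \supset D$, and that fixes $D$;

(b) an equivariant $K(k)$-linear retraction
$\psi \colon K(E) \to K(D)$;

(c) an absolute $\Lambda$-stable division subring
$F \subset A(E)((t))$ that contains the diagonal copy of $D((t))$.

\noindent The trivial group with $E = D$ and $F = D((t))$ is a system.
An \emph{enlargement} of a system is a system with larger $\Lambda$,
$E$, and $F$, whose action and retraction extend the given ones.

Let $G_r$ be the set of matrices in $M_r(F) \cap M_r(A(E)[[t]])$ whose
reduction modulo $t$ lies in $GL_r(A(D))$. Such a matrix is not a
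zero-divisor, so it is invertible over $F$. Hence, $G_r$ is a
$\Lambda$-stable subgroup of $GL_r(F)$. We let $G_r^0$ be the kernel of
the reduction, and we aim for a system in which $G_r^0$ is invisible in
homology. The following lemma allows us to adjoin generic series to $F$
without leaving the class of division rings.

\begin{lem}\label{generic}Let $F \subset A(E)((t))$ be a division
subring that contains $C$. For every $\xi$ in a set $X$, let
$$v_{\xi} = a_{\xi} + z_{\xi,1}t + z_{\xi,2}t^2 + \cdots,$$
where $a_{\xi} \in A(E)$, and where the entries of the $z_{\xi,i}$ are
distinct variables that form a set $Z$. Let $E' = U_k(E,Z)$. Then
$\xi \mapsto v_{\xi}$ extends to an embedding of $U_C(F,X)$ in
$A(E')((t))$.
\end{lem}

\begin{proof}Let $P$ be a full matrix over $F_C\langle X \rangle$. We
must show that the image $P(v)$ is invertible over $M_d(E'((t)))$, for
$d = n$ and $d = n+1$. We may assume that $X$ is finite. Let
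$E'' \supset E$ be obtained by adjoining a free variable over $k$
countably many times in succession. It has center $k$ and is infinite
dimensional, so $\Omega = E''((t))$ has center $C$ and is infinite
dimensional over $C$.

Let $P'$ be the matrix over a free ring $\Omega_C\langle X' \rangle$
obtained from $P$ by means of $F \to M_d(\Omega)$ and by substituting
generic $d \times d$-matrices for the variables. We claim that $P'$ is
full. By Bergman~\cite[Sect.~2]{bergman}, a coproduct of hereditary
rings over a division ring is hereditary, and its monoid of finitely
generated projective modules is the pushout of those of the factors.
Hence, the coproduct of $M_d(\Omega)$ and $U_C(F,X)$ over $F$ has the
form $M_d(R)$, where $R$ is a semifir. The matrix $P$ is invertible
over this ring. So $P'$ has an invertible value over the universal
field of $R$, and the claim follows.

Cohn's specialization lemma~\cite[Sect.~6.2]{cohn} states that, if a
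division ring $\Omega$ is infinite dimensional over its infinite center
$C$, then a full matrix over $\Omega_C\langle X' \rangle$ is invertible
for some values of the variables in $\Omega$. So $P(b)$ is invertible,
for some $b \in M_d(\Omega)^X$. For a central variable $\tau$, the
cokernel of the matrix $P(a + \tau(b-a))$ over $\Omega[\tau]$ is then
finite dimensional over $\Omega$. Hence, this matrix is invertible for
all but finitely many $\tau \in C$. Taking $\tau$ to be a large power
of $t$, we obtain a homomorphism $E_k\langle Z \rangle \to E''$ under
which $P(v)$ becomes invertible over $E''((t))$.

After multiplication by a power of $t$, the entries of $P(v)$ lie in
$E_k\langle Z \rangle[[t]]$. Now, a square matrix of power series over
a division ring $\kappa$ is invertible over $\kappa((t))$ if and only
if the corank of its reduction modulo $t^j$, as a $\kappa$-linear map,
is bounded in $j$. These coranks are bounded over $E''$, and they are
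no larger over the universal field $E'$.
\end{proof}

A subgroup $\Pi \subset \Lambda$ is \emph{isolated} if $h^j \in \Pi$
with $j \geqslant 1$ implies that $h \in \Pi$.

\begin{lem}\label{enlarge}Given a system, an isolated subgroup
$\Pi \subset \Lambda$, an element $a$ of $GL_r(A(D))$, and a map
$c \colon \Pi \to G_r^0$ with
$c(\delta\delta') = c(\delta)\,\delta(c(\delta'))$, there is an
enlargement with the same group $\Lambda$ in which some $v \in G_r$
with reduction $a$ satisfies $\delta(v) = vc(\delta)$, for all
$\delta \in \Pi$.
\end{lem}

\begin{proof}Let $v = a + z_1t + z_2t^2 + \cdots$, where each $z_i$ is
a pair of matrices of variables of sizes $rn$ and $r(n+1)$. Let $B_0$
be the $E$-vector space whose basis consists of $1$ and these
variables. Comparing coefficients in $\delta(v) = vc(\delta)$, we
obtain a semi-linear action of $\Pi$ on $B_0$ that extends the action
on $E$. Since $c(\delta)$ reduces to $1$, the entries of
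$\delta(z_i) - z_i$ involve only $1$ and the entries of the $z_j$ with
$j < i$. Let $B$ be the pushout of
$\operatorname{Ind}_{\Pi}^{\Lambda}B_0$ along
$\operatorname{Ind}_{\Pi}^{\Lambda}E \to E$. It has the basis
$\{1\} \cup Z$, where $Z$ consists of the entries of the $s(z_i)$, and
where $s$ ranges over representatives of $\Lambda/\Pi$, including $1$.

Let $B' \subset B$ be a finite dimensional $H$-stable subspace. Its
image in $B/E$ is supported on a finite $H$-stable set of cosets, and
since $\Pi$ is isolated, $H$ fixes each of these cosets. The filtration
by the index $i$ now shows that every $H$-factor is isomorphic to $E$.
As $\Lambda$ acts on $E$ without eigenvalues, $B$ is admissible. By
Thm.~\ref{extension}, the group $\Lambda$ acts on $E' = U_k(E,Z)$
without eigenvalues, and $\psi$ extends equivariantly to $K(E')$.

By Lemma~\ref{generic}, the ring $F$ and the entries of the
$r \times r$-matrices $s(v)$ generate a division subring
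$F' \cong U_C(F,X)$ of $A(E')((t))$. It is $\Lambda$-stable, because
$gs = s'\delta$ with $\delta \in \Pi$ implies that
$g(s(v)) = s'(v)\,s'(c(\delta))$. Both $E'$ and $F'$ are absolute by
Lemma~\ref{absolute}.
\end{proof}

\begin{prop}\label{congruence}There is a system such that, for all
$r \geqslant 1$, the reduction $G_r \to GL_r(A(D))$ is surjective, and
the projection $G_r^0 \rtimes \Lambda \to \Lambda$ induces an
isomorphism on integral homology.
\end{prop}

\begin{proof}Lemma~\ref{enlarge} with $\Pi = \Lambda$ and $c = 1$ lifts
any given element of $GL_r(A(D))$. Next, let $\Gamma \in \mathcal{N}$,
and let
$$\Gamma \to G_r^0 \rtimes \Lambda, \hskip6mm
\gamma \mapsto c(\gamma)l(\gamma),$$
be a homomorphism. We replace $\Lambda$ by $\Lambda \times \Gamma$,
where $\Gamma$ acts trivially. The graph $\Pi$ of $l$ is isolated,
since roots in an ordered group are unique, and $c$ is a cocycle on
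$\Pi$. Lemma~\ref{enlarge} with $a = 1$ gives an enlargement and an
element $v \in G_r^0$ such that
\begin{equation}\label{conjugate}
v^{-1} \cdot l(\gamma)\gamma \cdot v = c(\gamma)l(\gamma)\gamma.
\end{equation}
The factor $\Gamma$ centralizes the original group
$G_r^0 \rtimes \Lambda$.

Starting from the trivial system, we form a sequence of systems. Each
is obtained from its predecessor by performing these two constructions
transfinitely, for all $r$, all elements of $GL_r(A(D))$, and all
homomorphisms from groups in $\mathcal{N}$ to the group
$G_r^0 \rtimes \Lambda$ of the predecessor. By~(\ref{conjugate}), the
classifying spaces of the groups $G_r^0 \rtimes \Lambda$ form an
absorbing sequence, where $e$ is the retraction onto $\Lambda$, and
where $\mu$ is induced by multiplication. Prop.~\ref{absorbing} shows
that, for the union of the systems, the projection is an isomorphism on
homology with coefficients in every field, and hence, on integral
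homology.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{units}]We take the system of
Prop.~\ref{congruence}, order $\Lambda$, and define
$D' = F((\Lambda))$. By comparing Hochschild-Serre spectral sequences
over $GL_r(A(D))$, we see that
\begin{equation}\label{homology}
G_r \rtimes \Lambda \to GL_r(A(D)) \times \Lambda
\end{equation}
is a homology isomorphism. The same holds after pull-back along any
homomorphism to $GL_r(A(D))$, and in the colimit over $r$.

Thm.~\ref{retraction}, the inclusion $F \subset A(E)((t))$, Morita
invariance, Lemma~\ref{specialization}, and the map $\psi$ give maps
$$\begin{aligned}
K(D') \to K(F)_{h\Lambda}
& \to (K(E((t))) \oplus K(E((t))))_{h\Lambda} \cr
& \to (K(E) \oplus K(E))_{h\Lambda} \to K(D) \oplus K(D).
\end{aligned}$$
On $K(D)$, the composite is multiplication by $(n,n+1)$. We define
$\sigma$ to be the second component minus the first. It is a
retraction.

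Pulling back the acyclic map $BGL_m(D) \to BGL_m(D)^+$ to $S^q$ and
applying Thm.~\ref{kanthurston}, we find a group $\Gamma_0$, an acyclic
map $B\Gamma_0 \to S^q$, and a homomorphism
$\rho \colon \Gamma_0 \to GL_m(D)$ that represents $x$. We map
$\Gamma_1 = \Gamma_0 * \Gamma_0$ to
$$GL_m(D) \times GL_m(D) \subset GL_n(D) \times GL_{n+1}(D)
= GL_1(A(D))$$
by $(\rho,1)$ on the first factor and by $(1,\rho)$ on the second. Let
$G$ be the pull-back of $G_1 \rtimes \Lambda$ along this map. We choose
an ordered group $\Gamma$ and an acyclic map $B\Gamma \to BG$, and we
let $f$ be the composite
$$\Gamma \to G \to G_1 \rtimes \Lambda \subset D'^{\times}.$$
By~(\ref{homology}), the map $B\Gamma \to B\Gamma_1 \times B\Lambda$
induces an equivalence of suspension spectra. Moreover,
$\Sigma^{\infty}B\Gamma_1 \simeq S^q \vee S^q$.

To prove~(i), let $G_{\infty} \subset GL(F)$ be the union of the $G_r$.
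The canonical map from $BG_{\infty}$ to the zero component of
$\Omega^{\infty}K(F)$ is equivariant. Taking homotopy orbits and
applying the assembly map, we get a map
$$\theta \colon \Sigma^{\infty}(BGL(A(D))^+ \times B\Lambda) \simeq
\Sigma^{\infty}B(G_{\infty} \rtimes \Lambda) \to K(D').$$
On the first factor, it induces a homomorphism
$$\theta_* \colon K_q(D) \oplus K_q(D) = K_q(A(D)) \to K_q(D').$$
The restriction of $\theta$ to the subgroup $GL(D) \subset G_{\infty}$
is the canonical map, so $\theta_*(nx,(n+1)x)$ is the image of $x$. Let
$y \in \pi_q\Sigma^{\infty}B\Gamma$ correspond to the class $(n,n+1)$
in $\pi_q\Sigma^{\infty}B\Gamma_1$. Then $\theta$ also takes $y$ to
$\theta_*(nx,(n+1)x)$. On $B\Gamma$, the map $\theta$ is $[f] - [l]$,
where $l$ is the composite $\Gamma \to \Lambda \subset D'^{\times}$.
Since $y$ maps to zero in $\pi_q\Sigma^{\infty}B\Lambda$, we conclude
that $([f]-1)_*y$ is the image of $x$.

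To prove~(ii), we note that the class of the representation
$G_1 \rtimes \Lambda \subset D'^{\times}$ is obtained from the
equivariant map $\Sigma_+^{\infty}BG_1 \to K(F)$ by homotopy orbits and
assembly. The group $G_1$ lies in $A(E)[[t]]$ and reduces into $A(D)$.
So by the naturality in Lemma~\ref{specialization}, the composite of
this map with $K(F) \to K(A(E))$ factors equivariantly through
$$\Sigma_+^{\infty}BGL_1(A(D)) \to K(A(D)) \to K(A(E)),$$
where the action on the first two terms is trivial. Since $\psi$ is an
equivariant retraction, $\sigma \circ ([f]-1)$ is the composite of
$\Sigma^{\infty}B\Gamma \to \Sigma^{\infty}B\Gamma_1$ and the map
$(-x,x) \colon S^q \vee S^q \to K(D)$.

To prove~(iii), write $f(\gamma) = ca$ and $f(\gamma') = c'a'$ with
$c,c' \in G_1$ and $a,a' \in \Lambda$, and suppose that
$uca = \alpha c'a'u$ with $0 \neq u \in \bar{D}'$. Let $u_0b$ be the
leading term of $u$, where $u_0 \in \bar{F}^{\times}$ and
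$b \in \Lambda$. Then $ba = a'b$ and
$$u_0\,b(c) = \alpha c'\,a'(u_0).$$
Hence, $u_0$ intertwines the semi-linear operators $b(c)a'$ and
$\alpha c'a'$ on $\bar{E}((t))^n$. Both preserve the lattice
$\bar{E}[[t]]^n$. By the usual Brauer-Nesbitt argument, the composition
factors of the reduction modulo $t$ do not depend on the stable
lattice, so they are the same for the two operators. The first
components of the reductions of $b(c)$ and $c'$ lie in $GL_m(D)$.
Therefore, at least $n-m$ of these factors are isomorphic to
$(\bar{E},a')$, and at least $n-m$ are isomorphic to
$(\bar{E},\alpha a')$. Since $2(n-m) > n$, these two modules are
isomorphic. But $\Lambda$ acts on $E$ without eigenvalues, so
$\alpha = 1$.
\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{spectra}, \ref{algebras},
and~\ref{relative}}\label{proofs}

We first combine the results above to kill a single class.

\begin{prop}\label{kill}Let $D$ be absolute, let
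$\varphi \colon K(D) \to M$ be a map of $K(k)$-modules, and let
$x \in K_q(D)$ with $q \geqslant 1$ satisfy $\varphi_*x = 0$. Then
there is an absolute division ring $D'' \supset D$ such that $\varphi$
extends to $K(D'')$ and such that $x$ maps to zero in $K_q(D'')$.
\end{prop}

\begin{proof}Let $D'$, $\sigma$, $\Gamma$, and $f$ be as in
Thm.~\ref{units}, and let $U = U_k(D',\{v_1,\dots,v_q\})$. We let the
ordered group $\Lambda = \Gamma^q$ fix $D'$ and act on the variables by
$$(\gamma_1,\dots,\gamma_q)(v_i) = v_if(\gamma_i).$$
Then $B$ is the direct sum of the trivial representation and the
representations $f \circ \operatorname{pr}_i$ of rank one. It is
admissible by Thm.~\ref{units}(iii), and $\varphi\sigma([f]-1) = 0$ by
Thm.~\ref{units}(ii). So by Thm.~\ref{extension}, the map
$\varphi\sigma$ extends to $K(U)_{h\Lambda}$, and by
Thm.~\ref{retraction}, it extends further to the $K$-theory of the
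absolute division ring $D'' = U((\Lambda))$.

Let $\lambda_i \colon \Gamma \to D''^{\times}$ be the inclusion of the
$i$th factor of $\Lambda$, and let $R_i \subset D''$ be the subring
generated by $D'$ and by the $v_j^{\pm 1}$ and $\lambda_j(\Gamma)$ with
$j \leqslant i$. The image of $\lambda_i$ centralizes $R_{i-1}$, so we
have a pairing
$$K(R_{i-1}) \wedge K(\mathbb{Z}[\Gamma]) \to K(R_i).$$
The relation
$v_i^{-1}\lambda_i(\gamma)v_i = f(\gamma)\lambda_i(\gamma)$ shows that
$[f][\lambda_i] = [\lambda_i]$, or equivalently, that
$$[f]-1 = -([f]-1)([\lambda_i]-1) \in K(R_i)^0(B\Gamma).$$
The classes $[f]-1$ and $[\lambda_i]-1$ vanish on the $0$-skeleton of
$B\Gamma$, and the skeleton filtration is multiplicative. By induction,
the image of $[f]-1$ in $K(R_i)^0(B\Gamma)$ vanishes on the
$i$-skeleton. For $i = q$, it therefore induces zero on
$\pi_q\Sigma^{\infty}B\Gamma$. By Thm.~\ref{units}(i), the image of $x$
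in $K_q(R_q)$, and hence in $K_q(D'')$, is zero.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{relative}]We construct absolute
division rings $D = D_0 \subset D_1 \subset \cdots$ and compatible
extensions $\varphi_i \colon K(D_i) \to M$ of $\varphi$. Given $D_i$,
we first apply Prop.~\ref{kill} transfinitely to all classes in the
kernel of $\varphi_{i*}$. We then adjoin a free variable over $k$,
which is allowed by Thm.~\ref{extension} with the trivial group. It
commutes with no element of $D_i \smallsetminus k$. Let $\kappa$ be the
resulting division ring. Finally, we let
$$D_{i+1} = \kappa((s))((\partial^{-1}))$$
be the division ring of formal pseudo-differential operators, where $s$
and $\partial$ centralize $\kappa$ and $[\partial,s] = 1$. It is
absolute, and two applications of Lemma~\ref{specialization} give a
retraction $K(D_{i+1}) \to K(\kappa)$, which defines $\varphi_{i+1}$.

Let $D'$ be the union. It has center $k$, and the map $K(D') \to M$ is
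injective on homotopy groups by construction. It is surjective, since
it extends $\varphi$.

Let $\mathcal{W}$ be the Weyl algebra over $\mathbb{Z}$. The map
$\THH(D_i) \to \THH(D_{i+1})$ factors through the map
$$\THH(D_i) \wedge \mathbb{S} \to \THH(D_i) \wedge \THH(\mathcal{W})$$
induced by the unit. The latter is null, because $1 = [\partial,s]$ is
zero in $\pi_0\THH(\mathcal{W}) = \mathcal{W}/[\mathcal{W},\mathcal{W}]$.
Since $\THH$ commutes with filtered colimits, $\THH(D')$ is zero.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]Let $X$ be a wedge of spheres
with one $q$-sphere for every element of $\pi_qM$, where
$q \geqslant 1$. These elements and a generator of $\pi_0M$ define a
map of $K(k)$-modules $K(k) \wedge X_+ \to M$. By
Thm.~\ref{kanthurston}, there are an ordered group $\Lambda$ and an
acyclic map $B\Lambda \to X$. We let $\Lambda$ act trivially on $k$.
Then Thm.~\ref{retraction} gives a map
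$$K(k((\Lambda))) \to K(k) \wedge B\Lambda_+ \simeq
K(k) \wedge X_+ \to M,$$
which is surjective on homotopy groups and bijective on $\pi_0$. The
division ring $k((\Lambda))$ is absolute, so Thm.~\ref{relative}
applies.
\end{proof}

\begin{proof}[Proof of Thms.~\ref{spectra} and~\ref{algebras}]The
conditions in Thm.~\ref{spectra} are necessary, since a division ring
is an algebra over its prime field, and they are sufficient by
Thm.~\ref{main}. To obtain Thm.~\ref{algebras}, we apply
Thm.~\ref{main} to the $K(k)$-module
$\tau_{\leqslant 0}K(k) \oplus \tau_{\geqslant 1}K(A)$ and pass to
connected covers.
\end{proof}

\end{document}
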